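# Open sets of diffeomorphisms with infinitely many attractors

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every closed manifold of dimension at least two we construct, for some finite $r$, a nonempty open set of $C^r$ diffeomorphisms each of which has infinitely many sinks and infinitely many strange attractors. This disproves Palis's conjecture on the denseness of finitude of attractors in all sufficiently smooth classes, including $C^\infty$ and real analytic. The proof exhibits an open set of maps that renormalization sends into itself.

## 1. Introduction

Palis [Pa] conjectured that diffeomorphisms with finitely many attractors, whose basins cover almost every point, are $C^r$-dense. He also conjectured that finitude is typical in parameter families. The strongest earlier results in the opposite direction are the following.

- Newhouse [N] found open sets in which a *residual* set of diffeomorphisms has infinitely many sinks. Colli [Co] obtained infinitely many strange attractors on a *dense* subset, and asked whether this occurs with positive measure in families.
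- Berger [B1, B2] found, in dimension at least three and finite smoothness, open sets of families in which a *residual* set of families has infinitely many sinks at every parameter.
- Barrientos and Rojas [BR] proved the analogue for non-hyperbolic strange attractors, at almost every parameter.
- Berger, Crovisier and Pujals [BCP] proved germ-typicality of infinitely many sinks for local diffeomorphisms of surfaces. Mints and Turaev [MT] obtained, in sectionally dissipative Newhouse domains, a *dense* set of families with infinitely many sinks on an open set of parameters.

All these results create attractors by successive perturbations, so they leave the density conjecture untouched. Even typicality in families was open for surface diffeomorphisms and in the $C^\infty$ and analytic classes [BCP, MT].

As in [BR], a *strange attractor* is an attractor containing a dense orbit along which $\|Df^n\|\ge e^{cn}$ for some $c>0$.

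**Theorem A.** *Let $M$ be a closed connected manifold with $\dim M\ge2$. There are an integer $r$ and a nonempty open set $\mathcal U\subset\mathrm{Diff}^r(M)$ such that **every** $f\in\mathcal U$ has infinitely many sinks and infinitely many strange attractors.*

*If $\dim M\ge4$, or $M=S^3$ or $\mathbb T^3$, the strange attractors can be taken non-hyperbolic.*

Smooth and analytic diffeomorphisms are $C^r$-dense. Hence finitude of attractors is not dense in $\mathrm{Diff}^s(M)$ for $r\le s\le\infty$ or $s=\omega$. Moreover, every family in $\mathcal U$, generic or not, has infinitely many strange attractors at every parameter.

The integer $r$ is large and we do not compute it. On orientable surfaces our examples reverse orientation. We claim nothing about small $r$, orientation-preserving surface diffeomorphisms, or area-contracting ones.

Theorem A follows from a renormalization statement. Let $\mathbb B$ be the closed Euclidean unit ball in $\mathbb R^m$.

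**Theorem B.** *Let $m\ge2$, $r_0\ge1$, and let $\mathcal O$ be a nonempty open set of $C^{r_0}$ embeddings $\mathbb B\to\operatorname{int}\mathbb B$. There are a disjoint union $X\subset\mathbb R^m$ of $\mathbb B$ and finitely many closed boxes, integers $r\ge r_0$ and $T$, and a nonempty open set $\mathcal N$ of $C^r$ embeddings $X\to\mathbb R^m$, such that every $f\in\mathcal N$ satisfies:*

1. *$f|_{\mathbb B}\in\mathcal O$.*
2. *There is a $C^r$ embedding $h$ of a ball containing $X$ into $X$ such that the sets $f^th(X)$, $0\le t<T$, are pairwise disjoint subsets of $X\setminus\mathbb B$, and $h^{-1}f^Th|_X\in\mathcal N$.*

### The idea

We build a map $F$ that is a reversible computer. The leading digits of two coordinates hold a program. The remaining digits hold a point of $\mathbb R^m$, on which the program acts. A suitable program computes $F$, so $F$ is a renormalization of itself.

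A perturbation of $F$ would normally be amplified exponentially in the length of the program. Two devices prevent this.

First, the computer runs forwards and backwards many times, storing the data with varying signs and scales. The exponentially large first-order errors cancel, and only polynomial amplification remains (§4).

Second, a polynomially large error can be specified by logarithmically many digits. We can therefore correct it by choosing the program according to the perturbation (§6).

Several ideas are borrowed. The encoding of machines by maps is Moore's [Mo], and reversible computation goes back to Bennett [Ben]. Error-correcting self-simulation is due to Gács [Ga]. The cancellation is inspired by dynamical decoupling [KLV] and by masking in cryptography [ISW]. Lemma 2 is an Andersén–Lempert argument [AL], in the spirit of Turaev's universal maps [Tu]. Choosing an itinerary to absorb a perturbation is the principle behind blenders [BD].

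## 2. Preliminaries

### Seminorms

We use the maximum norm on $\mathbb R^m$ and $\mathbb C^m$. For a vector field $e$ and a local diffeomorphism $\Phi$, put
$$\Phi^*e=(D\Phi)^{-1}\,e\circ\Phi,\qquad [e]_{\rho,q}(u)=\max_{|\alpha|\le q}\frac{\rho^{|\alpha|}}{\alpha!}\,|\partial^\alpha e(u)|.$$

**Lemma 1.** *Suppose $\Phi$ extends holomorphically to the polydisc of radius $\rho'$ about $u$, where it satisfies $|\Phi-\Phi(u)|\le\rho/2$ and $\|(D\Phi)^{-1}\|\le\Lambda$. Then for every $q$ and every $C^q$ field $e$,*
$$[\Phi^*e]_{\rho',q}(u)\le2^m\Lambda\,[e]_{\rho,q}(\Phi(u)).$$

*Proof.* Replace $e$ by its Taylor polynomial of degree $q$ at $\Phi(u)$. This changes neither side. On the polydisc of radius $\rho/2$ the polynomial is bounded by $2^m[e]_{\rho,q}(\Phi(u))$. Apply Cauchy's estimates. ∎

### Weights

Fix distinct odd primes $p_1,\dots,p_8$, with product $P$, and integers $z_\nu$ such that
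$$\sum_\nu z_\nu P/p_\nu=1.\tag{1}$$
Choose nonzero rationals $\gamma_\nu(i)$, for $i\in\mathbb Z/p_\nu$, such that
$$\sum_{i\in\mathbb Z/p_\nu}\gamma_\nu(i)^{-1}=0\quad\text{for each }\nu,\tag{2}$$
and such that the $P$ products $\prod_\nu\gamma_\nu(i_\nu)$ are distinct. A generic rational solution of (2) will do: since $p_\nu\ge3$, no ratio $\gamma_\nu(i)/\gamma_\nu(i')$ with $i\ne i'$ is constant on the solution set.

Let $\Gamma\subset\mathbb Q^*$ be the group generated by $-1$, $2$ and the weights. Let $\mathbb A\subset\mathbb Q$ be the ring generated by $\Gamma$.

### A finitely generated pseudogroup

The *generators* are the following maps of $\mathbb R^m$ and their inverses. Coordinates not mentioned are unchanged.

- (G1) $u_i\mapsto\gamma u_i$, for $i=1,2$ and $\gamma$ equal to $-1$, $2$ or a weight.
- (G2) $u_i\mapsto u_i+1$, for $i=1,2$.
- (G3) The exchange of $u_1$ and $u_i$, for $i\ge3$.
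- (G4) $\mu:u_1\mapsto u_1/(1-u_1)$, on $|u_1|\le\frac12$.
- (G5) $u_1\mapsto u_1+u_2$ and $u_2\mapsto u_2+u_1$.

Let $\mathcal G$ consist of their finite compositions. Each is considered on the open set where every factor is applied in the interior of its domain. Then $\mathcal G$ contains the diagonal matrices over $\Gamma$, and the translations and elementary shears over $\mathbb A$.

**Lemma 2.** *The time-one map of a compactly supported smooth isotopy of $\mathbb R^m$ is, on any compact set, a $C^\infty$-limit of elements of $\mathcal G$.*

*Proof.* Let $\mathfrak g$ be the set of polynomial vector fields whose flow maps are such limits on compact subsets of their domains. By the product formulas for the flows of a sum and of a bracket, $\mathfrak g$ is a Lie algebra. It contains $\partial_i$ and $u_j\partial_i$ for $i\neq j$, so it is invariant under affine maps of determinant one. It contains $u_1^2\partial_1$, whose time-$2^{-j}$ map is conjugate to $\mu$ by a scaling.

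If $u_1^d\partial_1\in\mathfrak g$, then $\mathfrak g$ contains $l(u)^d\xi$ for every affine function $l$ and every vector $\xi$ with $dl(\xi)\ne0$. These fields span all fields of degree at most $d$. Starting from $d=2$, the identities
$$[u_1^2\partial_2,u_1u_2\partial_1]+2[u_1^2\partial_1,u_1u_2\partial_2]=u_1^3\partial_1,\qquad [u_1^2\partial_1,u_1^d\partial_1]=(d-2)u_1^{d+1}\partial_1$$
show that $\mathfrak g$ contains all polynomial fields. Finally, approximate the field generating the isotopy by polynomial fields that are piecewise constant in time. ∎

Set $D=140$. Let $Q_0,Q_1$ be the closed cubes of radius $\frac14$ about $0$ and $(1,0,\dots,0)$.

**Lemma 3.**

(a) *There are $\Psi_1,\dots,\Psi_d\in\mathcal G$, defined on $[-3,3]^m$, and a constant $C$ with the following property. Every $(D-1)$-jet of a vector field at a point of $[-2,2]^m$ is the jet of some $\sum\theta_i\Psi_i^*\partial_1$, with $0\le\theta_i\le C\,|\mathrm{jet}|$.*

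(b) *Let $A\sqcup A'$ be a finite disjoint union of smoothly embedded compact convex bodies, each lying in $A$ or in $A'$. Some element of $\mathcal G$ maps $A$ into $Q_0$ and $A'$ into $Q_1$.*

(c) *Some $\Xi\in\mathcal G$ maps each $Q_i$ into itself and satisfies $\|D\Xi\|\le\frac23$ and $\|(D\Xi)^{-1}\|\le\frac52$ on a complex neighbourhood of $Q_0\cup Q_1$.*

(d) *Some element of $\mathcal O$ is the restriction of an element of $\mathcal G$.*

*Proof.* (a) Given a polynomial field $Y$, choose a polynomial field $\tilde Y$ with $\partial_1\tilde Y=-Y$. The time-$\tau$ map $\Psi$ of $\tilde Y$ satisfies $\Psi^*\partial_1=\partial_1+\tau Y+O(\tau^2)$. By Lemma 2, we can therefore approximate the monomial fields of degree less than $D$, in $C^D$, by combinations of finitely many fields $\Psi_i^*\partial_1$. Sufficiently good approximations still give a basis of the jet space at each point, with uniformly bounded inverse. To make the coefficients nonnegative, add to the list each $\Psi_i$ followed by $u_1\mapsto-u_1$.

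(b) An isotopy shrinks each body to a tiny set and then, since $m\ge2$, moves these sets to any desired places. Apply Lemma 2.

(c) Apply Lemma 2 to an isotopy that contracts each $Q_i$ by $\frac12$ about its centre.

(d) A smooth element of $\mathcal O$, composed with a reflection if necessary, extends to the time-one map of a compactly supported isotopy. Apply Lemma 2. ∎

## 3. The machine and the map $F$

### 3.1. Letters

A *datum* is a pair $(\beta,u)\in\{0,1\}\times\mathbb R^m$. We call $\beta$ its *bank*, and call the datum *active* if $\beta=1$. Let $\eta$ be a small negative power of two, fixed in §3.3.

There are finitely many *letters*. Each names a partial bijection of data, called its *gate*.

- There is a letter for each generator of type (G1)–(G4), and for each of the four *couplings*
$$u_1\mapsto u_1\pm(1+\eta u_2),\qquad u_2\mapsto u_2\pm(1+\eta u_1).$$
These act on active data and fix all inactive data.
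- The *flip* changes $\beta$.
- The *test* changes $\beta$ if $|u_1|\le\frac13$, and keeps $\beta$ if $|u_1-1|\le\frac13$.
- Four letters $\circ,\bullet,\diamond,*$ act as the identity.

The inverse of a gate is a gate. Words are executed from left to right. A shear (G5) is spelled by $1/\eta$ repetitions of a coupling followed by the opposite unit translation. Thus every element of $\mathcal G$ is spelled by a word.

Fix spellings of the $\Psi_i$. Choose $N\ge10$ so that all intermediate images of $[-3,3]^m$ in these spellings lie in $[-N+1,N-1]^m$. This choice can be made independently of $\eta$. Put $Q=[-N,N]^m$.

### 3.2. The tape and the routines

The tape has the form
$$\text{left end},\quad n\text{ ordinary cells},\quad\text{centre},\quad n\text{ ordinary cells},\quad\text{right end}.$$
All symbols are rational numbers. An ordinary cell holds a letter or the blank $0$. Letters are coded by distinct large positive integers, with $\bullet=\circ+1$.

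The three special cells record eight *counters* $i_\nu\in\mathbb Z/p_\nu$. The right end, left end and centre hold, respectively,
$$\gamma^x=\prod_{\nu\in\{1,2,3,4,5\}}\gamma_\nu(i_\nu),\qquad \gamma^y=\prod_{\nu\in\{1,2,6,7,8\}}\gamma_\nu(i_\nu),\qquad \sigma=\sum_{\nu=3}^8\sigma_\nu(i_\nu).$$
The $\sigma_\nu(i)$ are positive integers, chosen so that the sums differ from each other and from all other symbols. Each counter is recorded in two cells. When the two records agree for every counter, $\sigma$ determines $\gamma^x/\gamma^y$.

The head sits between two cells. The symbols to its right form the *$x$-stack* and those to its left the *$y$-stack*. The top of each stack is next to the head. *Home* is the position immediately left of the centre. A *configuration* consists of the two stacks and one of finitely many control states.

An *ordinary step* changes the control state. It may also move the head by one cell, or rewrite symbols among the top two of each stack. A *gate step* changes the control state and applies a gate to the datum. The datum never influences the sequence of configurations.

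Let $w=w_1\cdots w_n$ be a word, indexed cyclically, and put $w^{(s)}=w_s\cdots w_{s+n-1}$.

**Routine $\mathsf S$.** It starts at home, with the left half blank and $w^{(s)}$ in the right half.

1. Copy $w_s$ into the control state.
2. Prepare to execute it, as follows.
   - For (G1) and (G2) acting on $u_2$, walk to the left end.
   - For the other generators, the test and $*$, walk to the right end.
   - For the couplings that change $u_2$, perform the *transfer* described below.
   - Otherwise stay at home.
3. Apply the gate.
4. Undo steps 2 and 1.
5. Carry $w_s$ to the last ordinary cell by successive exchanges with its right neighbour, and walk home.

The right half now holds $w^{(s+1)}$.

The *transfer* repeats the following loop until the cell right of the centre is blank. Walk to the left end. Carry the blank found there to the last ordinary cell by successive exchanges, jumping over the centre. Walk home. After $n$ repetitions, the word is in the left half and the right half is blank.

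Write $\mathsf S^{-1}$ for $\mathsf S$ run backwards, with the inverse gate.

**Routine $\mathsf C_\nu$.**

1. Visit the two cells recording $i_\nu$, and replace $i_\nu$ by $i_\nu+1$ in each. At the second, store in the control state a *flag* saying whether now $i_\nu=0$. Walk home.
2. If the flag is set, run $\mathsf S^{z_\nu}$.
3. Return to the second cell, erase the flag, and walk home.

The machine repeats the *round* $\mathsf C_1,\dots,\mathsf C_8$ forever. Different calls within a round use different control states. A gate step is the only step leaving its source state and the only step entering its target state.

The machine is locally reversible:

> **(R)** There is $\ell_1\ge2$, independent of $w$ and $n$, such that the control state and the top $\ell_1$ symbols of each stack determine both the next step and the previous step.

Indeed, each walk or carry begins and ends beside a special cell. The first repetition of the transfer is recognized by the blank left of the centre. Exchanges and increments are invertible. Finally, the control state forgets a letter or a flag only when it can be read beside the head.

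### 3.3. The map

Choose a symmetric closed interval $J$ such that all symbols lie in $\frac12J$. Choose a power of two $b\ge4$ such that the intervals $a+J/b$, for distinct symbols $a$, are disjoint.

For a stack $\omega=a_1\cdots a_j\gamma$, with end symbol $\gamma$, put
$$\langle\omega;t\rangle=a_1+a_2b^{-1}+\dots+a_jb^{1-j}+b^{-j}\gamma(1+\eta t).\tag{3}$$
We call the last summand the *end term*. Take $\eta$ so small that $\gamma(1+\eta t)\in\gamma+J/b$ whenever $t$ is a coordinate of a point of $Q$ or of its image under a gate.

Set $I(\omega)=\{\langle\omega;t\rangle:|t|\le N\}$. For a prefix without an end symbol, set
$$I(a_1\cdots a_j)=a_1+\dots+a_jb^{1-j}+b^{-j}J.$$
Two such intervals are disjoint unless one word is a prefix of the other.

Take one copy of $\mathbb R^m$, with first coordinates $x,y$, for each pair consisting of a control state and a bank. A configuration with stacks $\omega^x,\omega^y$ has the *chart*
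$$\phi(\beta,u)=\big(\langle\omega^x;u_1\rangle,\ \langle\omega^y;u_2\rangle,\ u_3,\dots,u_m\big),$$
with values in the copy given by its control state and $\beta$. Distinct configurations give disjoint images of $\{0,1\}\times Q$.

We now define the *pieces* of $X$ and the branches of $F$. Put $\ell_0=\ell_1+2$. Each box below is understood to be multiplied by $[-N,N]^{m-2}$, and is taken once for each bank.

**Ordinary steps.** Consider a control state and prefixes $\omega,\omega'$ that occur before an ordinary step. Each prefix consists of the top $\ell_0$ symbols, or of the whole stack if that is shorter. The piece is $I(\omega)\times I(\omega')$. The branch is the diagonal affine map that performs the step in (3) and leaves $t$ unchanged.

**Gate steps at an end.** At the right end the piece is $I(\gamma^x)\times J$, cut down to the domain of the gate. For the test this gives two pieces. The branch is the gate written in the coordinate $x=\gamma^x(1+\eta u_1)$. The left end is symmetric.

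**Gate steps at home.** The piece is $I(\sigma)\times J$. For couplings on the active bank, the branches are
$$x\mapsto x\pm\eta b^{-1}\frac{\gamma^x}{\gamma^y}\,y,\qquad y\mapsto y\pm\eta b\,\frac{\gamma^y}{\gamma^x}\,(x-\sigma).$$
Their coefficients depend only on $\sigma$. In the first case the left half is blank, so $y=b^{-n}\gamma^y(1+\eta u_2)$. In the second, $x-\sigma=b^{-n-1}\gamma^x(1+\eta u_1)$. Hence these branches perform the couplings exactly. All other branches at home only change the copy.

There are finitely many pieces, and they are disjoint. Their images are also disjoint. If two ordinary images meet, then by (R) they come from the same step, and undoing that step shows that the pieces coincide. Gate steps have their own target states, and for small $\eta$ the images belonging to different special symbols are disjoint.

Place the relevant bounded parts of the copies in one $\mathbb R^m$ by integer translations, far from each other and from $\mathbb B$. Add $\mathbb B$ as a last piece, with the branch given by Lemma 3(d). We obtain an embedding
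$$F:X=\bigsqcup_aX_a\longrightarrow\mathbb R^m.$$
**Every branch of $F$ belongs to $\mathcal G$, and $F$ does not depend on $w$ or $n$.**

If a step leads from the chart $\phi$ to the chart $\phi'$ and applies the gate $g$, with $g=\mathrm{id}$ for an ordinary step, then
$$F\circ\phi=\phi'\circ g.\tag{4}$$
Data interior to $Q$ and to the domain of $g$ are sent by $\phi$ to the interior of a piece.

### 3.4. The field $H$

Fix $\nu$ with $z_\nu>0$. On the pieces that execute $*$ on the active bank, in the first call of $\mathsf S$ within $\mathsf C_\nu$, define
$$H=\frac{p_\nu}{P}\,\eta\gamma^x\,(y-y_0)\,\partial_x,\qquad y_0=\frac{\circ}{1-b^{-1}}.$$
Put $H=0$ on all other pieces. Thus $H$ is affine on each piece.

The open set in Theorem B will be
$$\mathcal N=\big\{F\circ(\mathrm{id}+\varepsilon(\kappa H+v)):\ \|v\|<1\big\},\qquad \|v\|=\sup_X\,[v]_{R,r}.\tag{5}$$
Here each branch of $F$ is extended analytically to a neighbourhood of its piece.

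We shall choose, in this order, $R\le1$, a large integer $k$ that determines $\kappa$, then $r\ge D+4$, and finally $\varepsilon$. Until §7, the constants $C,\rho>0$ and those implicit in $O(\cdot)$ may depend on $F$ and $R$. They do not depend on $k$, $r$, $v$ or the word.

## 4. Cancellation

Let $n\ge2\ell_0$. Start the machine at time $0$, at the beginning of a round, with word $w^{(1)}$ and all counters zero. Run it for all $t\in\mathbb Z$, and let $\phi_t$ be the chart at time $t$.

Each time has a *label* $s(t)\in\mathbb Z$, with $s(0)=1$. A call of $\mathsf S^{\pm1}$ changes the label by $\pm1$, so that between calls the tape holds $w^{(s(t))}$. During a call leading from $s$ to $s+1$, or back, the label is $s$.

By the Chinese remainder theorem, the counters take each of their $P$ joint values once in $P$ consecutive rounds. By (1), these rounds increase the label by exactly one. Consequently:

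> For each $\nu$, every pair (label, counter values) occurs exactly once at the start of $\mathsf C_\nu$.

Fix $\nu$, the label at the start of $\mathsf C_\nu$, the value the flag will take, and an integer $l$. The times at which such a run of $\mathsf C_\nu$ makes its $l$-th step form a *situation* $\pi$.

All times in a situation have the same label, control state, head position and ordinary cells. The seven counters other than $i_\nu$ range independently over all their values; we call them *free*. There are $O(n^2)$ situations with a given label.

For a vector field $V$ on $X$, define
$$E_\pi(V)=\sum_{t\in\pi}\phi_t^*V.$$
This is a field on $\{0,1\}\times Q$, restricted to the domain of the gate if the step is a gate step.

For $\ell\ge\ell_0$, the *$\ell$-view* of $\pi$ consists of:

- $\nu$, the flag value and the control state;
- which stack contains the centre;
- the top $\ell$ symbols of each stack, with special symbols replaced by the names "centre" and "end".

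**Lemma 4.** *Let $\|v\|\le1$.*

(a) *For every situation, $[E_\pi(v)]_{\rho,r-3}\le C$.*

(b) *If $\pi,\pi'$ have the same $\ell$-view, possibly for different words, then $\|E_\pi(v)-E_{\pi'}(v)\|_{C^D}\le Cb^{-\ell}$.*

*Proof.* Let $d_x,d_y$ be the numbers of symbols above the two end symbols, so that $d_x+d_y=2n+1$. The components of $E_\pi(v)$ after the second are not amplified. The first two are treated symmetrically, and the first is
$$\eta^{-1}b^{d_x}\sum_{t\in\pi}\frac{v_1(\phi_t(\beta,u))}{\gamma_t^x}.\tag{6}$$

By (2), a summand in the numerator that is independent of some free counter among $i_1,\dots,i_5$ contributes zero. We use this to replace $v_1$ by differences. In each difference we delete terms of (3), or summands of $\sigma$, lying below the top $\ell_0$ symbols. The resulting points, and the segments joining them, stay in the same piece.

*Case 1: $d_x<\ell_0$.* The factor $b^{d_x}$ is already bounded.

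*Case 2: $\ell_0\le d_x\le n+\ell_0$.* Then $d_y\ge\ell_0$ and $d_x-d_y\le2\ell_0$. One of $i_1,i_2$ is free, and it enters $\phi_t$ only through the two end terms. Subtract the value of $v_1$ at the point where both end terms are deleted. The difference is an integral of first derivatives, with factors $b^{-d_x}$ and $b^{-d_y}$. These absorb $b^{d_x}$.

*Case 3: $d_x=n+1+j$ with $j\ge\ell_0$.* Then $d_y=n-j$, and the centre contributes $b^{-j}\sigma$ to $x$.

First delete the end term of $x$. The resulting change in $v_1$ is an integral of first derivatives with a factor $b^{-d_x}$, which absorbs $b^{d_x}$.

In what remains, two free counters among $i_3,i_4,i_5$ enter the argument of $v_1$ only through their separate summands of $b^{-j}\sigma$. Applying (2) to both replaces $v_1$ by a second difference. This is an integral of $\partial_x^2v_1$ with a factor $b^{-2j}$, and
$$b^{d_x-2j}=b^{d_y+1}.$$
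If $d_y<\ell_0$, this is bounded. Otherwise use a free counter among $i_1,i_2$, which now enters the argument only through the end term of $y$. One more difference gives the missing factor $b^{-d_y}$.

In every case, each component of $E_\pi(v)$ is a sum of boundedly many terms
$$\int_{[0,1]^3}l(u)\,(\partial^{\alpha'}v_i)(A_\tau u)\,d\tau,\qquad|\alpha'|\le3,$$
where the function $l$ and the diagonal maps $A_\tau$ are affine with bounded coefficients. Part (a) follows, using $(\alpha+\alpha')!\le2^{|\alpha|+|\alpha'|}\alpha!\,\alpha'!$.

The view determines the case and, for given counter values, the piece. It also determines the coefficients of $l$ and $A_\tau$ up to $O(b^{-\ell})$. In particular, the factor $b^{d_x-d_y}$ in Case 2 is determined if the centre is in view, and is at most $b^{-\ell}$ otherwise. Since $r\ge D+4$, part (b) follows from the mean value theorem. ∎

## 5. A word that computes $F$

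Put $\lambda=b^{-k}$. Given a word, its *frames* are the maps from $X$ to data defined by
$$G_0(u)=(1,\lambda u),\qquad G_s=(\text{gate of }w_s)\circ G_{s-1}.$$
We shall mark some positions $c$, including the first and the last, as *checkpoints*. The nonempty parts of $G_c(X)$ in the two banks are the *clusters* of $c$.

**Lemma 5.** *There is $R>0$ such that, for all large $k$, there is a word of length $O(k/\lambda)$, not containing $*$, whose last frame is $(1,\lambda F)$ and which has the following properties.*

(a) *All data lie in $[-3,3]^m$, at distance at least $1/C$ from the boundaries of the domains of the gates applied to them.*

(b) *Clusters lie in $[-2,2]^m$ and have diameter at most $C\lambda$. Each $G_c$ extends holomorphically to the polydisc of radius $3R$ about any point of $X$, with*
$$\|DG_c\|\le C\lambda,\qquad\|(DG_c)^{-1}\|\le C\lambda^{-4}.$$

(c) *Each letter is assigned to a checkpoint $c$. Over each cluster of $c$, the frames before and after that letter have the form $\Theta\circ G_c$. The map $\Theta$ takes values in a single bank and is holomorphic on the complex $1/C$-neighbourhood of the cluster, with*
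$$\|D\Theta\|\le C,\qquad\|(D\Theta)^{-1}\|\le C/\lambda.$$

(d) *For each piece $X_a$ there is a distinguished checkpoint at which exactly the points of $X_a$ are active, and $G_c(u)=(1,\lambda u)$ on $X_a$.*

*Proof.* **Small-scale generators.** For a generator $g$, we realize $u\mapsto\lambda g(u/\lambda)$ on active data of size $O(\lambda)$.

- If $g$ is linear, use its spelling.
- If $g=\mu^{\pm1}$, repeat its letter $1/\lambda$ times, with a checkpoint after each repetition.
- To obtain $u_1\mapsto u_1\pm\lambda$, let $U$ be the shear $u_1\mapsto u_1\pm\lambda u_2$. Spell it in $O(k)$ letters by scaling $u_2$ by $\lambda$, applying a unit shear, and scaling back. Then apply, in order, $u_2\mapsto u_2+1$, $U$, $u_2\mapsto u_2-1$, $U^{-1}$. Translations of $u_2$ are symmetric.

Put a checkpoint after each such realization, and assign its letters to the preceding checkpoint. Their partial products satisfy (c). To act on the other bank, use flips, which we treat like linear generators.

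**Sorting.** Let $A,A'$ be as in Lemma 3(b), and let $\Psi$ be the map given there. Put $k'=\log_2(1/\lambda)$ and $\Omega=\Xi^{2k'}\circ\Psi$. On a fixed complex neighbourhood of $A\cup A'$,
$$\|D\Omega\|\le C(4/9)^{k'}\le C\lambda,\qquad \|(D\Omega)^{-1}\|\le C(25/4)^{k'}\le C\lambda^{-3}.$$
The sets $\Omega(A)\subset Q_0$ and $\Omega(A')\subset Q_1$ have diameter at most $\lambda$.

Starting with active data $\lambda(A\cup A')$, do the following.

1. Apply $\Omega$ at small scale.
2. Multiply all coordinates by $1/\lambda$, apply the test, and multiply both banks by $\lambda$.
3. Undo step 1 in both banks.

The net effect is to make $\lambda A$ inactive and to leave $\lambda A'$ active.

Inside step 2 put a single checkpoint, just after the test, and assign all letters of step 2 to it. The corresponding maps $\Theta$ are products of coordinate permutations and diagonal matrices with entries in $[\lambda,1]$. So (c) holds. The reversed word, with inverse letters, merges the two banks again.

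**The whole word.** Choose an integer vector $\tau$ such that $X+\tau$ is disjoint from $F(X)$. Translate by $\tau$ at small scale. Then treat the pieces one at a time. For $X_a$:

1. Sort so that only $X_a+\tau$ is active.
2. Translate by $-\tau$ at small scale. This gives the checkpoint in (d).
3. Apply the branch $F|_{X_a}\in\mathcal G$ at small scale.
4. Merge $F(X_a)$ with the other data.

Sorting and merging are possible because the translated pieces and the images of the pieces are pairwise disjoint. We have used $O(k)$ small-scale generators, so the length is $O(k/\lambda)$.

Except inside step 2 of a sort or merge, each checkpoint frame is, on each piece, of the form
$$\lambda\cdot\mu_t\circ g\circ\Xi^j\circ g',\qquad 0\le j\le2k',\quad |t|\le1.$$
Here $g,g'$ belong to a finite list independent of $k$. The map $\mu_t(u_1)=u_1/(1-tu_1)$ is a fraction of a permitted application of $\mu^{\pm1}$, so its denominator stays away from zero. The iterates of $\Xi$ preserve a fixed complex neighbourhood of $Q_0\cup Q_1$. Hence (b) holds for some fixed $R$. At the remaining checkpoints it follows from the bounds on $\Omega$. Property (a) holds by construction when $k$ is large. ∎

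## 6. Tuning

Set
$$\ell=12k,\qquad\kappa=\lambda^{-126}.$$
A *dial* with *setting* $j$ is the word
$$\circ^{\,j}\ \bullet\ \circ^{\,400k-2j}\ \bullet\ \circ^{\,j}\ *.$$
A *coarse* dial allows $0\le j\le134k$. A *fine* dial allows $120k\le j\le134k$.

At every checkpoint of the word in Lemma 5, insert the following block. For each $i=1,\dots,d$, write the spelling of $\Psi_i$, then $200bk$ coarse dials and $200bk$ fine dials, and then the inverse spelling of $\Psi_i$. Write a flip, do the same for the other bank, and write another flip.

The block acts as the identity. Assign its letters to that checkpoint. Lemma 5(c) remains true, and all data stay a fixed distance inside $Q$ and inside the domains of the gates.

Since $P$ rounds increase the label by one, there is a constant $s_0$ such that
$$s(t')>s(t)-s_0\quad\text{whenever }t'\ge t.\tag{7}$$
Prefix the word by $\circ^{s_0}\diamond$ and append $\circ^{s_0}$. Assign these letters to the first and last checkpoints. Call the result $w$. Its frames and its length $n=O(k^3/\lambda)$ do not depend on the settings.

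For large $k$,
$$\#\{\pi:1\le s(\pi)\le n\}=O(n^3)\le\lambda^{-4}.\tag{8}$$

A situation $\pi$ with label $s$ has a frame $G_\pi$, equal to $G_{s-1}$ or $G_s$ according to its control state. It is the same for all times in $\pi$, because backward calls exactly undo forward calls. Define
$$L_w(V)=\sum_{1\le s(\pi)\le n}G_\pi^*E_\pi(V).$$
We shall see in §7 that this is the derivative of renormalization at $F$.

The next lemma will show that turning fine dials hardly changes the error they are meant to correct. Partition the letters of $w$ into *groups*. Each fine dial without its final $*$ is one group, and every other letter is a group by itself.

**Lemma 6.** *For each group, the multiset of $\ell$-views of the situations labelled in that group is independent of the fine settings.*

*Proof.* Put $\ell'=2\ell+3$, and call a subword of length $\ell'$ a *factor*. Each $\bullet$ in a fine dial has at least $10\ell$ letters $\circ$ on both sides. So the number of occurrences of each factor in the cyclic word $w$ is independent of the fine settings.

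Apart from transfers, the situations with label $s$ make up a fixed list of passes over the tape, possibly carrying $w_s$. Their multiset of views is determined by the first and last $\ell'$ letters of $w^{(s)}$ and by its factor counts. It is therefore determined by the cyclic factor counts and by the window of radius $\ell'$ around the cut before $w_s$.

For a one-letter group, this window is independent of the fine settings. As $s$ runs through a fine dial, the multiset of these windows is independent of them. This settles all situations outside transfers.

Transfers occur only for one-letter groups. For such a group, the first and last $2\ell'$ letters of $w^{(s)}$ are fixed, and hence so are the views taken near or beyond the extremities of the word.

Consider any other factor, centred at position $p$ of $w^{(s)}$. The views taken at its middle are determined by the factor, the control state, and its signed distance from the centre cell, truncated to $[-\ell',\ell']$. During the $n$ repetitions, each intermediate value of that distance occurs once. The two extreme values occur $p+\mathrm{const}$ and $n-p+\mathrm{const}$ times.

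Thus the multiset of views depends only on the number of occurrences of each factor and on the sum of their positions. Changing a setting by one moves the two letters $\bullet$ by one place in opposite directions. This preserves both quantities for every factor containing $\bullet$. It then also preserves them for the factor $\circ^{\ell'}$, which occupies the remaining affected positions. ∎

**Proposition 7.** *If $k$ is large enough, then for every $r\ge D+4$ and every $v$ with $\|v\|\le1$, the dials can be set so that*
$$[L_w(\kappa H+v)-\kappa H]_{R,r-3}\le\tfrac14\quad\text{on }X.$$

*Proof.* Let $K$ be a cluster of a checkpoint $c$, and fix $p_K\in K$. For each situation whose letter is assigned to $c$, write $G_\pi=\Theta_\pi\circ G_c$ over $K$. Summing over these situations, put
$$e_K(V)=\sum_\pi\Theta_\pi^*E_\pi(V).$$
This field is defined on a ball of fixed radius about $p_K$.

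If $K$ is the distinguished active cluster of $X_a$, put $Y_K(u)=\kappa\lambda H_a(u/\lambda)$, where $H_a$ is the affine field $H|_{X_a}$. Otherwise put $Y_K=0$. The coefficients of $Y_K$ are $O(\kappa)$, and
$$L_w(V)-\kappa H=\sum_cG_c^*\big(e_K(V)-Y_K\big).\tag{9}$$
At a point $u\in X$, the cluster $K$ in each term is the one containing $G_c(u)$.

*The effect of $v$.* By (8) and Lemmas 1, 4(a) and 5(c), after decreasing $\rho$,
$$[e_K(v)]_{\rho,r-3}\le C\lambda^{-5}.\tag{10}$$
The group and the view of $\pi$ determine $\Theta_\pi$. By Lemmas 6 and 4(b), an arbitrary change of all the fine settings therefore changes $e_K(v)$, in $C^D$, by at most
$$C\lambda^{-5}b^{-\ell}=C\lambda^7.\tag{11}$$

*The effect of $H$.* When the $*$ of a dial with setting $j$ is executed, the $y$-stack begins with $\circ^j\bullet\circ^{400k-2j}$. Hence $y-y_0=b^{-j}+O(\lambda^{266})$. Exactly one situation with this label uses the pieces carrying $H$, and it contains $P/p_\nu$ times. It contributes $(b^{-j}+O(\lambda^{266}))\partial_1$ on the active bank, with an affine remainder, and zero on the other bank. Thus, in the seminorm of (10),
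$$e_K(\kappa H)=\sum_{i=1}^d\theta_{K,i}\,\Psi_i^*\partial_1+O(\lambda^{100}),\qquad\theta_{K,i}=\kappa\sum b^{-j}.\tag{12}$$
The last sum runs over the dials belonging to $K$ and $\Psi_i$.

*Setting the dials.* We have $\kappa b^{-120k}=\lambda^{-6}$ and $\kappa b^{-134k}=\lambda^8$. Use base-$b$ expansions, and put unused dials at $j=134k$. The coarse dials can then contribute any number in $[0,C\kappa]$ to $\theta_{K,i}$, up to an error $O(k\lambda^8)$. The fine dials can contribute any number in $[0,\lambda^{-6}]$, with the same accuracy.

By Lemma 3(a), set the coarse dials so that their contribution to (12) matches the $(D-1)$-jet of $Y_K$ at $p_K$, up to $O(\lambda^7)$.

Next compute all the fields $e_K(v)$ with an arbitrary reference setting of the fine dials. By (10) and Lemma 3(a), the fine dials can be set so that their contribution cancels the jets of these reference fields, up to $O(\lambda^7)$. By (11), making these settings changes the fields $e_K(v)$ by only $O(\lambda^7)$.

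*Conclusion.* The field $Z_K=e_K(\kappa H+v)-Y_K$ now has $(D-1)$-jet $O(\lambda^7)$ at $p_K$, and satisfies $[Z_K]_{\rho,r-3}\le C\kappa$. Since $\operatorname{diam}K\le C\lambda$, Taylor's formula gives, for any fixed $C'$,
$$[Z_K]_{C'\lambda,\,r-3}\le C(\lambda^7+\kappa\lambda^D)\le C\lambda^7\quad\text{on }K.$$
By Lemmas 1 and 5(b), each term of (9) has $[\,\cdot\,]_{R,r-3}\le C\lambda^3$. There are $O(k/\lambda)$ checkpoints. The total is $O(k\lambda^2)$, uniformly in $r$. ∎

## 7. Proof of Theorem B

Fix a large $k$ as in Proposition 7. Only finitely many words $w$ are now involved. Let $T$ be the duration of $nP$ rounds. It is the same for all these words, and
$$\phi_{t+T}=\phi_t,\qquad s(t+T)=s(t)+n.$$

Let $V=\kappa H+v$ with $\|v\|<1$, and let $f=F\circ(\mathrm{id}+\varepsilon V)$. Choose $w$ by Proposition 7.

For $t\in\pi$ put $\Phi_t=\phi_t\circ G_\pi$. For labels at most $s_0$ below $1$ or above $n$, use the frame $G_0$ or $G_n$, respectively. This is consistent because the corresponding letters are $\circ$. By (7), it covers all times used below.

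Each $\Phi_t$ maps $X$ into $\operatorname{int}X\setminus\mathbb B$. By (4), $F\Phi_t=\Phi_{t+1}$. Also $\Phi_T=\Phi_0F$, where $\Phi_0$ is affine. Hence, for small $\varepsilon$, on a neighbourhood of $X$,
$$\Phi_0^{-1}f^T\Phi_0=F\circ\psi_{T-1}\circ\dots\circ\psi_0,\qquad\psi_t=\Phi_t^{-1}\circ(\mathrm{id}+\varepsilon V)\circ\Phi_t.\tag{13}$$

### Removing a boundary term

The first-order term in (13) is $\sum_{0\le t<T}\Phi_t^*V$. In $L_w(V)$, the same terms are summed over $1\le s(t)\le n$. To compare the two sums, put
$$\chi(t)=\mathbf 1_{t\ge0}-\mathbf 1_{s(t)\ge1},\qquad B=\sum_t\chi(t)\,\Phi_t^*V.$$

By (7), $\chi$ has finite support, and on that support the frame is $u\mapsto(1,\lambda u)$. So $B$ is defined on a whole ball containing $X\cup F(X)$ in its interior. For these times we also have $\Phi_{t+T}=\Phi_tF$. Since
$$\mathbf 1_{0\le t<T}-\mathbf 1_{1\le s(t)\le n}=\chi(t)-\chi(t-T),$$
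we obtain
$$\sum_{0\le t<T}\Phi_t^*V=L_w(V)+B-F^*B.\tag{14}$$

Set $h=\Phi_0\circ(\mathrm{id}-\varepsilon B)$. Then $h^{-1}f^Th=F\circ(\mathrm{id}+\varepsilon W)$, where
$$\mathrm{id}+\varepsilon W=\big(F^{-1}(\mathrm{id}-\varepsilon B)F\big)^{-1}\circ\psi_{T-1}\circ\dots\circ\psi_0\circ(\mathrm{id}-\varepsilon B).\tag{15}$$
We must show that $\|W-\kappa H\|<1$.

### Estimating $W$

From now on, $O(\varepsilon)$ may depend on $k$ and $r$, but it is uniform in $v$. We use two consequences of the chain rule.

- Conjugating $\mathrm{id}+\varepsilon V$ by a fixed analytic map $\Phi$ gives $\mathrm{id}+\varepsilon(\Phi^*V+O(\varepsilon))$, with the remainder measured in $C^r$.
- Suppose the $W_l$ are bounded in $C^r$, and the composition of the maps $(\mathrm{id}+\varepsilon W_l)^{\pm1}$ is $\mathrm{id}+\varepsilon W$. Then, for $|\alpha|\le r$,
$$\partial^\alpha W(u)=\sum_l\pm\,\partial^\alpha W_l(u_l)+O(\varepsilon),\qquad u_l=u+O(\varepsilon).$$

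For $|\alpha|\le r-3$, we may replace $u_l$ by $u$ at a cost $O(\varepsilon)$. By (14) and (15), $W=L_w(V)+O(\varepsilon)$ in $C^{r-3}$. Proposition 7 gives
$$[W-\kappa H]_{R,r-3}\le\tfrac14+O(\varepsilon).$$

For the three highest orders no cancellation is needed. Each $\Phi_t$ maps the polydisc of radius $2R$ about a point near $X$ into a polydisc of radius $C\lambda\le R/2$. By Lemma 1, $[\Phi_t^*V]_{2R,r}\le C_k$, where $C_k$ is **independent of $r$**. The number of terms is also independent of $r$, and $H$ is affine. Therefore, with a larger $C_k$,
$$\frac{R^{|\alpha|}}{\alpha!}\,|\partial^\alpha(W-\kappa H)|\le C_k2^{-r}+O(\varepsilon),\qquad r-2\le|\alpha|\le r.$$

Choose $r\ge\max(r_0,D+4)$ with $C_k2^{-r}\le\frac14$. Then choose $\varepsilon$ small. We obtain $\|W-\kappa H\|\le\frac12$, so $h^{-1}f^Th\in\mathcal N$.

### The remaining assertions

For small $\varepsilon$, the set (5) is an open set of embeddings, and its elements restrict on $\mathbb B$ to elements of $\mathcal O$.

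The initial counters recur at the start of a round only after a multiple of $P$ rounds. The letter $\diamond$ occurs exactly once in $w$, so the initial configuration first recurs at time $T$. By reversibility, the configurations at times $0\le t<T$ are distinct.

The compact sets $\Phi_t(X)$, $0\le t<T$, are therefore pairwise disjoint and lie in $\operatorname{int}X\setminus\mathbb B$. For small $\varepsilon$ the same holds for the sets $f^th(X)$. This proves Theorem B. ∎

## 8. Proof of Theorem A

Let $f\in\mathcal N$. Iterating Theorem B gives maps $f_0=f$ and $f_{l+1}=h_l^{-1}f_l^Th_l$ in $\mathcal N$. The ball
$$B_l=h_0\cdots h_{l-1}(\mathbb B)$$
is mapped into its interior by $f^{T^l}$. The return map is $C^r$-conjugate to $f_l|_{\mathbb B}\in\mathcal O$. By property 2 and induction, the sets $f^t(B_l)$, for $l\ge0$ and $0\le t<T^l$, are pairwise disjoint.

So every $f\in\mathcal N$ has infinitely many disjoint cycles of trapping balls, with return maps conjugate to elements of $\mathcal O$. It remains to realize this on $M$ and to choose $\mathcal O$.

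We use the disc theorem [Hi, Ch. 8, §3]. Two finite families of disjoint smooth embeddings of closed $m$-balls in a connected $m$-manifold, $m\ge2$, differ by an ambient isotopy. If the manifold is orientable, corresponding embeddings must have the same orientation.

**Case 1: $\dim M=m$, and $M$ is non-orientable or has an orientation-reversing diffeomorphism.** This includes all closed surfaces, all spheres and $\mathbb T^3$.

Regard $\mathbb R^m$ as a chart of $M$, and take the analytic element of $\mathcal N$ given by $v=0$. Factor each of its orientation-preserving branches into two orientation-reversing maps, passing through a new piece placed far away. All branches now reverse orientation. Enlarge the pieces slightly to disjoint smooth balls. By the disc theorem, the branches extend to a smooth diffeomorphism $g_0$ of $M$.

Every $g$ that is $C^r$-close to $g_0$ induces an element of $\mathcal N$, by using $g$ or $g^2$ on each piece. Hence $g$ has infinitely many disjoint cycles of trapping balls as above.

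**Case 2: $\dim M=m+q$ with $q\ge1$.** Take $g_0$ on $S^m=\mathbb R^m\cup\{\infty\}$ from Case 1, chosen to fix $\infty$. On $S^m\times\mathbb R^q$ put
$$\hat g_0(u,\xi)=(g_0(u),\delta O\xi),$$
where $O$ is a reflection. For small $\delta>0$, the sphere $S^m\times\{0\}$ is $r$-normally hyperbolic and attracting. By [HPS, Theorem 4.1], every $C^r$-nearby map has an attracting invariant $C^r$ sphere, on which it is conjugate to a map $C^r$-close to $g_0$.

Choose a ball in $\mathbb R^{m+q}$ whose interior contains all the pieces. On this ball $\hat g_0$ is an orientation-preserving embedding into $\mathbb R^{m+q}$. In a chart of $M$, it therefore extends to a diffeomorphism of $M$.

Let $f$ be $C^r$-close to that extension. A fixed cutoff function produces a map close to $\hat g_0$ that agrees with $f$ near the pieces. Apply Case 1 on its invariant sphere. The resulting cycles of balls lie where the map agrees with $f$. Since the sphere is normally attracting, the attractors in these cycles are attractors of $f$.

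**Choice of $\mathcal O$.** For the first assertion take $m=2$. Let $\mathcal O$ be a small $C^1$-neighbourhood of an embedding of the disc that has a hyperbolic sink and a Plykin attractor [Pl]. Both persist under perturbation. Cases 1 and 2 cover every $M$.

For the second assertion take $m=3$. Bonatti and Díaz [BD] proved that the product of a nontrivial transitive hyperbolic attractor with the identity of the circle is approximated by maps having a $C^1$-robustly transitive non-hyperbolic attractor. Apply this to an orientation-preserving Plykin map of a disc. The product map of the solid torus is isotopic to the inclusion. So it, and its small perturbations, extend to embeddings $\mathbb B\to\operatorname{int}\mathbb B$ that also have a hyperbolic sink. Let $\mathcal O$ be a small neighbourhood of such an extension of a Bonatti–Díaz map.

In both cases the nontrivial attractors have a uniformly expanded subbundle. Take a nonzero vector $\xi$ of that bundle at a point with dense forward orbit. For small $c>0$, the sequence $e^{-cn}|Df^n\xi|$ tends to infinity. The iterate at which it is smallest has a dense orbit and satisfies $\|Df^n\|\ge e^{cn}$ for all $n\ge0$. So these attractors are strange, and Theorem A is proved. ∎

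## References

[AL] E. Andersén, L. Lempert, *On the group of holomorphic automorphisms of $\mathbb C^n$*, Invent. Math. 110 (1992).

[BR] P. G. Barrientos, J. D. Rojas, *Typical coexistence of infinitely many strange attractors*, arXiv:2102.08316.

[Ben] C. H. Bennett, *Logical reversibility of computation*, IBM J. Res. Develop. 17 (1973).

[B1] P. Berger, *Generic family with robustly infinitely many sinks*, Invent. Math. 205 (2016).

[B2] P. Berger, *Emergence and non-typicality of the finiteness of the attractors in many topologies*, Proc. Steklov Inst. Math. 297 (2017).

[BCP] P. Berger, S. Crovisier, E. Pujals, *Germ-typicality of the coexistence of infinitely many sinks*, arXiv:2103.16697.

[BD] C. Bonatti, L. J. Díaz, *Persistent nonhyperbolic transitive diffeomorphisms*, Ann. of Math. 143 (1996).

[Co] E. Colli, *Infinitely many coexisting strange attractors*, Ann. Inst. H. Poincaré Anal. Non Linéaire 15 (1998).

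[Ga] P. Gács, *Reliable computation with cellular automata*, J. Comput. System Sci. 32 (1986).

[Hi] M. Hirsch, *Differential Topology*, Springer, 1976.

[HPS] M. Hirsch, C. Pugh, M. Shub, *Invariant Manifolds*, Lecture Notes in Math. 583, 1977.

[ISW] Y. Ishai, A. Sahai, D. Wagner, *Private circuits: securing hardware against probing attacks*, CRYPTO 2003.

[KLV] K. Khodjasteh, D. Lidar, L. Viola, *Arbitrarily accurate dynamical control in open quantum systems*, Phys. Rev. Lett. 104 (2010).

[MT] D. Mints, D. Turaev, *High order tangencies, paratangencies, and universal dynamics*, arXiv:2611.29561.

[Mo] C. Moore, *Generalized shifts: unpredictability and undecidability in dynamical systems*, Nonlinearity 4 (1991).

[N] S. Newhouse, *Diffeomorphisms with infinitely many sinks*, Topology 13 (1974).

[Pa] J. Palis, *A global view of dynamics and a conjecture on the denseness of finitude of attractors*, Astérisque 261 (2000).

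[Pl] R. V. Plykin, *Sources and sinks of A-diffeomorphisms of surfaces*, Mat. Sb. 94 (1974).

[Tu] D. Turaev, *Maps close to identity and universal maps in the Newhouse domain*, Comm. Math. Phys. 335 (2015).
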